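# The KPZ Equation for Infinite Systems of Competing Brownian Particles without Skew-Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-sided infinite systems of ranked Brownian particles whose diffusion coefficients and parameters of collision are arbitrary periodic functions of the rank. Generically, such a system is not skew-symmetric, and no formula for a stationary distribution of its gaps is known. We prove that if the mean asymmetry $\varepsilon$ of collisions is small, then the particle counting function can be coupled with a solution of the KPZ equation. The error is polynomially smaller than the fluctuations, and the coupling lasts polynomially longer than the KPZ time scale $\varepsilon^{-4}$. Consequently, a ranked particle has Tracy–Widom fluctuations, and long sums of gaps are Gaussian with an explicit variance. The main tool is a quantitative local equilibrium theorem whose proof uses no stationary distribution.

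## 1. Introduction

Let $B_k$, $k\in\mathbb Z$, be independent standard Brownian motions on a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\mathbf P)$. We consider particles $\ldots\le Y_{-1}\le Y_0\le Y_1\le\ldots$ governed by
$$dY_k=\sigma_k\,dB_k+q_k^+\,dL_{(k-1,k)}-q_k^-\,dL_{(k,k+1)},\qquad q_{k+1}^++q_k^-=1. \tag{1.1}$$
The local time $L_{(k,k+1)}$ is continuous, nondecreasing, and grows only when the gap $Z_k=Y_{k+1}-Y_k$ vanishes. Finite systems of this type are due to Karatzas, Pal and Shkolnikov [KPS]. Sarantsev [S] constructed one-sided infinite ones, together with stationary gap distributions, continuing the work of Pal and Pitman [PP]. These distributions are products of exponentials under the *skew-symmetry condition*
$$(q_{k-1}^-+q_{k+1}^+)\sigma_k^2=q_k^-\sigma_{k+1}^2+q_k^+\sigma_{k-1}^2. \tag{1.2}$$
Without (1.2), they are in general only known as limits. Three questions arise.

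(a) How does a particle fluctuate over long times?

(b) What do the gaps look like on large scales?

(c) Do the answers depend on (1.2)?

For constant $\sigma_k$ and $q_k^\pm$, much is known. Symmetric collisions give Gaussian fluctuations of order $t^{1/4}$ [Har, DT]. Asymmetric collisions give an exactly solvable model in the Kardar–Parisi–Zhang (KPZ) class [SS, WFS, NQR]. Recently, Banerjee, Budhiraja and Rudzis [BBR] derived the KPZ equation from this model under weak asymmetry, starting from i.i.d. exponential gaps. We answer (a)–(c) under weak asymmetry for all periodic coefficients.

Fix an integer $\ell\ge1$ and $K\ge2$. Assume that $\sigma_k$ and $q_k^\pm$ are $\ell$-periodic, with $K^{-1}\le\sigma_k\le K$ and $q_k^\pm\ge K^{-1}$. Define the *mean asymmetry*
$$\varepsilon=\frac1\ell\sum_{k=1}^\ell\log\frac{q_k^-}{q_{k+1}^+}.$$
We take $\varepsilon>0$; negative values reduce to this case by reflection. Define *masses* by $m_{k+1}/m_k=q_k^-/q_{k+1}^+$. Then $m_k=\mu_ke^{\varepsilon k}$ with periodic $\mu_k$, which we normalize to have average $1$. Put
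$$\nu=\frac1\ell\sum_{k=1}^\ell\mu_k\sigma_k^2,\qquad \chi=\frac1\ell\sum_{k=1}^\ell\mu_k^2\sigma_k^2,\qquad \Lambda=\log^2(1/\varepsilon).$$
Condition (1.2) says that $(m_{k+1}\sigma_{k+1}^2-m_k\sigma_k^2)/(m_k+m_{k+1})$ does not depend on $k$. It forces $\mu_k\sigma_k^2$ to be constant up to $O(\varepsilon)$. Thus our systems can be far from skew-symmetric even as $\varepsilon\to0$.

Let $N_y(x)=\max\{k:y_k\le x\}$ and $N(t,x)=N_{Y(t)}(x)$. We assume that the initial configuration $y$ has $N_y(0)=0$ and, for all $x,x'$,
$$|N_y(x)-N_y(x')-(x-x')|\le\log^2(\varepsilon^{-1}+|x|+|x'|)\sqrt{1+|x-x'|}+\varepsilon\Lambda|x-x'|. \tag{1.3}$$
This covers $y_k=k$, Lipschitz profiles on the KPZ scale, and, with probability tending to one, a Poisson process of unit intensity.

For a space-time white noise $\xi$, let $\mathcal Z$ be the Itô solution of
$$\partial_t\mathcal Z=\tfrac D2\partial_x^2\mathcal Z+\varepsilon\sqrt\chi\,\mathcal Z\xi. \tag{1.4}$$
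Then $H=\varepsilon^{-1}\log\mathcal Z$ is the Hopf–Cole solution of the KPZ equation
$$\partial_tH=\tfrac D2\partial_x^2H+\tfrac{D\varepsilon}2(\partial_xH)^2+\sqrt\chi\,\xi. \tag{1.5}$$

**Theorem 1.1.** *There is a number $D=\nu+O(\varepsilon)$, depending only on the coefficients, with the following property. Let $Y$ be the approximative version of (1.1) (see Section 3), started from $y$ satisfying (1.3). Then $Y$ can be coupled with the solution of (1.5) with $H(0,\cdot)=N_y$ so that, for every $n$,*
$$\mathbf P\Big(\sup_{t\le\varepsilon^{-4-1/200},\ |x|\le\varepsilon^{-5}}|N(t,x)-H(t,x)|>\varepsilon^{-1+1/100}\Big)\le C(n,\ell,K)\,\varepsilon^n.$$

In particular, on compact sets the rescaled field
$$\varepsilon N(\varepsilon^{-4}T,\ \varepsilon^{-2}X-D\varepsilon^{-3}T)-\varepsilon^{-1}X+\tfrac12D\varepsilon^{-2}T$$
is within $\varepsilon^{1/100}$ of the solution of $\partial_Th=\frac D2\partial_X^2h+\frac D2(\partial_Xh)^2+\sqrt\chi\,\xi$ with the same initial data. Since $T$ may also diverge, we obtain the following.

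**Corollary 1.2.** *Let $y_k=k$. Let $\varepsilon\to0$, with $t\le\varepsilon^{-4-1/200}$ and $T:=\varepsilon^4\chi^2t/D\to\infty$. Then:*

*(i) $-2T^{-1/3}\big(\varepsilon Y_0(t)+D\varepsilon^2t/2-T/24\big)$ converges in law to the GOE Tracy–Widom distribution;*

*(ii) the process $a\mapsto\varepsilon\sqrt{\nu/\chi}\sum_{0\le k<a/\varepsilon^2}(Z_k(t)-1)$ converges in law to a standard Brownian motion.*

So $Y_0(t)$ fluctuates on the scale $(\varepsilon t)^{1/3}$. The effective variance $\chi/\nu$ of the gaps need not have the Poisson value $1$. For example, if $\sigma_k\equiv1$ and $\mu_k=1+(-1)^k\beta$, it equals $1+\beta^2$.

The closest earlier result is [BBR]. For constant coefficients, our mass function below is the Hopf–Cole transform of [SS, BBR], and we use the same cancellation of local times. Other derivations of the KPZ equation rely on an exact transform [BG], on an explicit stationary distribution [GJ, DGP, GRS], or on a linear equation at small scales [HQ]. Yang [Y] treated exclusion processes with unknown stationary distributions. His models are vanishing perturbations of simple exclusion, so Bernoulli measures remain locally almost invariant. Here no explicit reference measure is available, even at $\varepsilon=0$.

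The difficulty is that the mass function solves the heat equation only up to an error of total size $\varepsilon^{-1}$. We must average this error out to relative precision $o(\varepsilon)$. To do so, we show that its conditional mean at length scale $R$ decays essentially like $R^{-3/2}$. We compare an arbitrary configuration with a lattice having the same local height and slope, absorb the remaining difference by Girsanov's theorem, and remove the slope by Brownian scaling. The constant $D$ is constructed along the way.

This induction on scales is in the spirit of the Boltzmann–Gibbs principles of [GJ, Y] and of quantitative homogenization [AD]. The coupling by change of measure comes from [ATW]. We do not treat fixed asymmetry, or rank-dependent drifts, which break Brownian scaling.

### 1.1. Organization of the paper

Section 2 collects facts about finite systems, and Section 3 constructs the infinite ones. Section 4 states the local equilibrium theorem. Section 5 states the comparison with (1.4). Section 6 contains the proofs, and the Appendix contains two technical lemmata.

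## 2. Background: finite systems of competing Brownian particles

### 2.1. Conventions

By a linear time change we assume $\nu=1$. This multiplies the time horizon by a bounded factor, which the proof allows. We always take $\varepsilon$ small. Constants $C$ depend only on $\ell$, $K$ and the constants implicit in the hypotheses.

A quantity is *negligible* if it is $O(\varepsilon^n)$ for every $n$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $X\prec a$, or $X=O_\prec(a)$, if $|X|\le\Lambda^Ca$ w.o.p. for some $C$.

The heat semigroup and kernel with variance $t$ are $P_t$ and $p_t$. The $L^n(\Omega)$ norm is $\|\cdot\|_n$. We often use that a continuous martingale reaches distance $a$ from its starting point before its bracket exceeds $v$ with probability at most $2e^{-a^2/2v}$.

### 2.2. The mass function

A *configuration* is a nondecreasing sequence $y\in[-\infty,\infty]^{\mathbb Z}$ with $y_k\to\pm\infty$ as $k\to\pm\infty$. Its *labels* are the indices of its finite entries. Infinite entries do not move and do not collide. For an interval $I\subset\mathbb Z$, the restriction $y^I$ replaces the entries below $I$ by $-\infty$ and those above $I$ by $+\infty$.

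With finitely many labels, (1.1) has a unique solution for any continuous driving functions, and the solution is a Lipschitz function of them [HR, KPS]. With $\Pi_k=m_kq_k^-L_{(k,k+1)}$, the equation reads
$$m_k\,dY_k=m_k\sigma_k\,dB_k+d\Pi_{k-1}-d\Pi_k. \tag{2.1}$$
Define
$$M_y(x)=\sum_{k\le N_y(x)}m_k,\qquad M(t,x)=M_{Y(t)}(x),\qquad f_D(n)=\sum_{k\le n}m_k(\sigma_k^2-D).$$
The periodic sequences $\mu_k-1$ and $\mu_k(\sigma_k^2-1)$ have mean zero. Summation by parts therefore gives, for $D=1+O(\varepsilon)$,
$$M_y=e^{\varepsilon N_y}(\varepsilon^{-1}+O(1)),\qquad |f_D(n)|\le Ce^{\varepsilon n},\qquad f_D(n+\ell)=e^{\varepsilon\ell}f_D(n). \tag{2.2}$$
Shifting all labels by a multiple of $\ell$ preserves (1.1), and multiplies $M$ and $f_D(N)$ by the same constant.

The local times cancel in Itô's formula for $\sum_km_k\varphi(Y_k)$. Hence, for every $D$, in the sense of distributions,
$$dM=\tfrac D2\partial_x^2M\,dt+\tfrac12\partial_x^2f_D(N)\,dt-\sum_km_k\sigma_k\delta_{Y_k}\,dB_k. \tag{2.3}$$

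### 2.3. Comparison techniques

Put $\mathsf d_{\kappa,x}(y,y')=\int|M_y(z)-M_{y'}(z)|\operatorname{sech}(\kappa(z-x))\,dz$.

**Lemma 2.1.** *Let $Y,Y'$ be finite systems with the same driving Brownian motions, which need not be independent. Let $\kappa>0$.*

*(i) The process $e^{-C\kappa^2t}\mathsf d_{\kappa,x}(Y(t),Y'(t))$ is a supermartingale.*

*(ii) For each label $k$, so are $e^{-C\kappa^2t}\sum_{j\le k}m_je^{\kappa Y_j(t)}$ and $e^{-C\kappa^2t}\sum_{j\ge k}m_je^{-\kappa Y_j(t)}$.*

*(iii) If $Y,Y'$ have the same labels, then $\max_k|Y_k-Y_k'|$ is nonincreasing.*

Call a configuration *local* if all its labels are $O(1/\varepsilon)$. Its masses are then comparable to $1$, and $f_D(N)$ is bounded. Local systems are always driven by independent Brownian motions.

**Lemma 2.2.** *Let $y,y'$ be local, with the same label set $I$ and $\max_k|y_k-y_k'|\le\Delta$. Then the laws of $Y(t)$ and $Y'(t)$ are at total variation distance at most $C\Delta\sqrt{|I|/t}$.*

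## 3. Existence of infinite systems

As in [S], we obtain infinite systems as limits of finite ones.

**Lemma 3.1.** *Suppose that all $y_k$ are finite and $\sum_km_ke^{-3\varepsilon|y_k|}<\infty$. The driving Brownian motions need not be independent. As $I\uparrow\mathbb Z$, the systems started from $y^I$ converge in probability, componentwise and locally uniformly in time, to a locally finite solution $Y$ of (1.1) and (2.3). For each $s$, the process $Y(s+\cdot)$ is obtained from $Y(s)$ in the same way. For $\kappa\ge3\varepsilon$, the expectation bounds and maximal inequalities given by Lemma 2.1(i), (ii) remain valid.*

We call $Y$ the *approximative version*. Condition (1.3) implies the hypothesis of this lemma.

## 4. Local equilibrium

Put $R_0=\varepsilon^{-9/10}$. All scales $r,R$ below lie in $[\varepsilon^{-1/100},R_0]$. Let $\frac12\le\rho\le2$ and $1\le A\le R$. A local configuration $y$ is *$(R,\rho,c,A)$-flat* if
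$$|N_y(x)-\rho x-c|\le A\quad\text{for }|x|\le R\Lambda.$$

**Theorem 4.1.** *There is $D=1+O(\varepsilon)$ such that, for every $(R_0,1,c,\varepsilon^{-3/4})$-flat $y$ and every $t\in[R_0^2,2R_0^2]$,*
$$|\mathbf E_yf_D(N(t,0))|\le C\varepsilon^{1.03}.$$

The trivial bound is $O(1)$. What matters is that the exponent exceeds $1$. The proof uses three lemmata.

**Lemma 4.2.** *Let $Y$ be local, and let $Y'$ be a finite or infinite system with the same driving Brownian motions. If $\mathsf d_{1/R,x}(y,y')$ is negligible and $1\le t\le4R^2$, then $N(t,x)=N'(t,x)$ w.o.p. The hypothesis holds if both systems are local and $N_y(z)=N_{y'}(z)$ for $|z-x|\le R\Lambda/4$.*

**Lemma 4.3.** *Let $y$ be local, $0\le t\le\varepsilon^{-2}$, and $\partial_xP_{t+1}M_y(x)\le C$. Then*
$$M(t,x)-P_tM_y(x)\prec1+t^{1/4}. \tag{4.1}$$
*Suppose that $y'$ satisfies the same assumptions, has the same labels, and $\max_k|y_k-y_k'|\le\Delta$. With the same driving Brownian motions,*
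$$M(t,x)-M'(t,x)-P_t(M_y-M_{y'})(x)\prec\sqrt{1+\Delta}. \tag{4.2}$$

**Lemma 4.4.** *Let $y$ be $(R,\rho,c,A)$-flat and $R^2/4\le t\le4R^2$. Put $h=\varepsilon^{-1}\log(\varepsilon P_tM_y)$. Uniformly in $|x|,|x'|\le R$,*
$$h(x)=\rho x+c+\tfrac12\varepsilon\rho^2t+O(A),\qquad h'(x)=\rho+O(A/R),\qquad h''(x)=O(A/R^2), \tag{4.3}$$
$$N(t,x)-h(x)\prec\sqrt R,\qquad N(t,x)-N(t,x')-h(x)+h(x')\prec\sqrt{1+|x-x'|}. \tag{4.4}$$
*In particular, uniformly in $|x|\le r\Lambda\le R$,*
$$N(t,x)-N(t,0)-h'(0)x\prec\sqrt r+A(r/R)^2. \tag{4.5}$$

Write $G_t(y)=\mathbf E_yf_D(N(t,0))$. Let $\mathcal C(R)$ be the class of $(R,\rho,c,A)$-flat configurations with $A\prec\sqrt R$ and $\rho-1\prec R^{-1/6}$. Consider the statement

> $\mathsf H(R,\eta)$: there is $D=1+O(\varepsilon)$ such that $G_{R^2}(y)\prec\eta$ for all $y\in\mathcal C(R)$.

The constant in this bound may depend on the constants defining $\mathcal C(R)$, but $D$ may not.

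**Proposition 4.5.** *Let $R\le\varepsilon^{-7/10}$, $R^{49/50}\le r\le R^{99/100}$, and $\varepsilon^2\le\eta\le1$. Then $\mathsf H(r,\eta)$ implies $\mathsf H(R,(r/R)^{3/2}\eta)$.*

## 5. Approximation by the stochastic heat equation

Fix $D$ from Theorem 4.1. To have estimates uniform in space, we first make the system periodic on a very large scale.

Let $n_*\asymp\varepsilon^{-10}$ be a multiple of $\ell$. Keep $B_k$ for $-n_*/2<k\le n_*/2$, and extend by $B_{k+n_*}=B_k$. Keep $y_k$ for $|k|\le n_*/3$, and extend by $y_{k+n_*}=y_k+n_*$, with equal spacing in the remaining part of each period. By Lemma 3.1, the resulting *periodized system* satisfies $Y_{k+n_*}=Y_k+n_*$ at all times. In this section, $Y$ denotes this system. By (1.3),
$$|\log M(0,x)-\log M(0,x')-\varepsilon(x-x')|\le C\varepsilon\Lambda\sqrt{1+|x-x'|}+C\varepsilon^2\Lambda|x-x'|. \tag{5.1}$$

Call a function $U$ *$(\alpha,\delta)$-regular* if $\|U-V\|_\infty\le\delta$ for some $C^1$ function $V$ with $|V'-\varepsilon|\le\alpha$. For the functions below, $V$ can be chosen measurably, with $V(x)-\varepsilon x$ periodic. By (5.1), inf-convolution and mollification,
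$$\log M(0,\cdot)\ \text{is}\ (\alpha,\ C\varepsilon^2\Lambda^2/\alpha+C\varepsilon\Lambda)\text{-regular whenever }\alpha\ge C\varepsilon^2\Lambda. \tag{5.2}$$

Put $\tau=R_0^2$ and $t_j=j\tau$. Let $\zeta$ be the first time $t$ at which, for some $j$, one of the following occurs:

- $t\in[t_j,t_{j+1}]$ and $|Y_k(t)-Y_k(t_j)|\ge R_0\Lambda$ for some $k$;
- $t=t_{j+1}$ and $\|\log M(t_{j+1})-\log P_\tau M(t_j)\|_\infty>\varepsilon^{0.54}$.

**Proposition 5.1.** *For $t_j\le\varepsilon^{-5}$, the following hold on $\{\zeta>t_j\}$.*

*(i) The function $\log M(t_j,\cdot)$ is $(\varepsilon^{1.16},\varepsilon^{0.54})$-regular.*

*(ii) The probability $\mathbf P(\zeta\le t_{j+2}\mid\mathcal F_{t_j})$ is negligible.*

*(iii) For all $t\in[t_{j+1},t_{j+2}]$ and all $x$,*
$$\big|\mathbf E[f_D(N(t,x))1_{\{t<\zeta\}}\mid\mathcal F_{t_j}]\big|\le C\varepsilon^{2.03}M(t_j,x).$$

Let $S\asymp\varepsilon^{-4+1/200}$ be a multiple of $\tau$. Put $Q_t=P_{Dt}$, with kernel $g_t$.

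**Proposition 5.2.** *There is an $n_*$-periodic white noise $\xi$ with the following property. Let $iS\le\varepsilon^{-5}/2$, and let $\mathcal Z^{(i)}$ solve (1.4) from time $iS$ with initial data $M(iS,\cdot)$. On the event that $\zeta>iS$ and $\log M(iS,\cdot)$ is $(S^{-1/2},1)$-regular, conditionally w.o.p., for all $t\in[iS,(i+1)S]$,*
$$\|\log M(t)-\log\mathcal Z^{(i)}(t)\|_\infty\le\varepsilon^{1/40},\qquad \|\log M(t)-\log Q_{t-iS}M(iS)\|_\infty\le\varepsilon^{1/1000}. \tag{5.3}$$

## 6. Proofs

### 6.1. Proof of Lemma 2.1

Put $u_k=Y_k-Y_k'$. When $\Pi_k$ grows, $u_{k+1}\le u_k$. When $\Pi_k'$ grows, $u_{k+1}\ge u_k$. If the label sets agree, then (2.1) gives, for convex $\varphi\in C^1$,
$$d\sum_km_k\varphi(u_k)=\sum_k\big(\varphi'(u_{k+1})-\varphi'(u_k)\big)(d\Pi_k-d\Pi_k')\le0. \tag{6.1}$$
Taking $\varphi(u)=(|u|-\Delta)_+^2$ proves (iii).

For (i), let $W'=w=\operatorname{sech}(\kappa(\cdot-x))$. Since both configurations are ordered,
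$$\mathsf d_{\kappa,x}(Y,Y')=\sum_km_k|W(Y_k)-W(Y_k')|.$$
Let $s_k$ be the sign of $Y_k-Y_k'$. If both entries are finite, $u_k$ has finite variation, and $W(Y_k)-W(Y_k')$ is $u_k$ times a positive semimartingale. Otherwise $s_k$ is constant. In either case,
$$d|W(Y_k)-W(Y_k')|=s_k\,d\big(W(Y_k)-W(Y_k')\big).$$
The collision terms add up to
$$\sum_k(s_{k+1}-s_k)\big(w(Y_k)\,d\Pi_k-w(Y_k')\,d\Pi_k'\big)\le0.$$
Since $|w''|\le\kappa^2w$, the Itô terms are at most $C\kappa^2\mathsf d_{\kappa,x}\,dt$. This proves (i).

In (ii), all collision terms cancel except one at the end of the sum, and that one is nonpositive.

### 6.2. Proof of Lemma 2.2

For $s<t$, add to $Y_k'$ the drift $(Y_k-Y_k')/(t-s)$. This is well posed because the solution map is Lipschitz. By the computation (6.1), the norm $(\sum_km_ku_k^2)^{1/2}$ at time $s$ is at most $1-s/t$ times its initial value.

So the two systems coincide at time $t$, and the added drift has Euclidean norm at most $C\Delta\sqrt{|I|}/t$. By Girsanov's theorem, adding it costs relative entropy at most $C\Delta^2|I|/t$. Apply Pinsker's inequality.

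### 6.3. Proof of Lemma 3.1

We have $\mathsf d_{3\varepsilon,0}(y^I,y)\to0$. By Lemma 2.1(i), the finite systems are Cauchy in this metric, locally uniformly in time, in probability. Lemma 2.1(ii) shows that each particle stays bounded in probability. It also shows that particles with large $|k|$ are unlikely to visit a given compact set, uniformly in $I$. This gives componentwise convergence and local finiteness, and (2.3) passes to the limit.

Take a smooth $\varphi$ which vanishes near $-\infty$ and has slope $1$ on $[-a,\infty)$. The only collision term in Itô's formula for $\sum_{j\le k}m_j\varphi(Y_j)$ is $-\varphi'(Y_k)\,d\Pi_k$. Since $a$ is arbitrary, the local times converge too, and (1.1) holds in the limit.

At time $s$, the finite system started from $y^I$ and the restriction $Y(s)^I$ both converge to $Y(s)$. So Lemma 2.1(i) gives the assertion about $Y(s+\cdot)$. The bounds pass to the limit by Fatou's lemma.

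### 6.4. Proof of Lemma 4.2

Apply Lemma 2.2 to $y$ and a translate of $y$. This gives $\mathbf P(|Y_k(t)-x|\le\delta)\le C\delta\varepsilon^{-1/2}$ for each $k$.

Suppose that no particle of $Y(t)$ is within $\delta\le1$ of $x$, and that $N(t,x)\ne N'(t,x)$. By monotonicity, the counting functions differ on an interval of length $\delta$ adjacent to $x$. Thus $\mathsf d_{1/R,x}(Y(t),Y'(t))\ge\delta/C$. By Lemma 2.1(i),
$$\mathbf P(N(t,x)\ne N'(t,x))\le C\delta\varepsilon^{-3/2}+C\mathsf d_{1/R,x}(y,y')/\delta.$$
Take $\delta=\mathsf d_{1/R,x}(y,y')^{1/2}$. In the last case of the lemma, $\mathsf d_{1/R,x}(y,y')\le C\varepsilon^{-1}Re^{-\Lambda/4}$, which is negligible.

### 6.5. Proof of Lemma 4.3

Write $v=t+1-s$ and
$$X(s)=\partial_xP_vM(s)(x)=\sum_km_kp_v(x-Y_k(s)).$$
Use (2.3) with $D=1$. Since $f_1(N)$ is bounded, the drift of $X$ is $O(v^{-3/2})$. Since $(p_v')^2\le Cv^{-3/2}p_v$, its bracket grows at rate at most $Cv^{-3/2}X$. The function $v^{-3/2}$ is integrable on $[1,\infty)$, and $X(0)\le C$. Hence $X$ reaches $\Lambda$ before time $t$ with probability at most $2e^{-\Lambda/C}$. That is, $\sup_{s\le t}X(s)\prec1$.

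The Gaussian tail is bounded by a multiple of the density. Therefore
$$|M(t,x)-P_1M(t)(x)|\le CX(t),\qquad |P_tM_y-P_{t+1}M_y|(x)\le CX(0).$$
Apply (2.3) to $P_vM(s)(x)$. Its drift is $O(1/v)$, so
$$M(t,x)=P_tM_y(x)-\sum_km_k\sigma_k\int_0^tp_v(x-Y_k(s))\,dB_k(s)+O_\prec(1).$$
The bracket of this martingale is at most $C\int_0^tv^{-1/2}X(s)\,ds\prec\sqrt{1+t}$. This proves (4.1).

For (4.2), Lemma 2.1(iii) gives $|Y_k-Y_k'|\le\Delta$. The function $\sqrt{p_v}$ is bounded by $v^{-1/4}$ and is $Cv^{-3/4}$-Lipschitz. Hence
$$\big(p_v(x-Y_k)-p_v(x-Y_k')\big)^2\le C\min(1,\Delta^2/v)\,v^{-1/2}\big(p_v(x-Y_k)+p_v(x-Y_k')\big).$$
So the difference of the two martingales has bracket $\prec\int_0^\infty\min(1,\Delta^2/v)v^{-1/2}\,dv=4\Delta$.

### 6.6. Proof of Lemma 4.4

Write $\varepsilon M_y(z)=e^{\varepsilon(\rho z+c)}(1+\varepsilon\vartheta(z))$. Then $\vartheta=O(A)$ for $|z|\le R\Lambda$, and $|\vartheta(z)|\le C\varepsilon^{-1}e^{2\varepsilon|z|}$ everywhere. We have
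$$h(x)=\rho x+c+\tfrac12\varepsilon\rho^2t+\varepsilon^{-1}\log\big(1+\varepsilon P_t\vartheta(x+\varepsilon\rho t)\big).$$
On $[-2R,2R]$, the $j$th derivative of $P_t\vartheta$ is $O(A/R^j)$. Since $\varepsilon A\le\varepsilon R\le\varepsilon^{1/10}$, (4.3) follows.

Flatness gives $\partial_xP_{t+1}M_y\le C$ on $[-R,R]$. Put $\delta(x)=M(t,x)-P_tM_y(x)$. By (4.1), $\delta(x)\prec\sqrt R$. By (4.2) with $y'=y+x-x'$, we have $\delta(x)-\delta(x')\prec\sqrt{1+|x-x'|}$.

By (2.2),
$$N(t,x)-h(x)=\varepsilon^{-1}\log\big(1+\delta(x)/P_tM_y(x)\big)+O(1).$$
Here $P_tM_y\asymp\varepsilon^{-1}$ has bounded derivative, and $\varepsilon\sqrt R\,|x-x'|\le\sqrt{|x-x'|}$. This gives (4.4) for fixed $x,x'$. Uniformity follows from a union bound on a unit grid and monotonicity of $N$. Finally, (4.5) follows from (4.3) and (4.4).

### 6.7. Proof of Proposition 4.5

Take $D$ from $\mathsf H(r,\eta)$. Put
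$$\theta=(r/R)^{3/2}\ge R^{-0.03},\qquad \Delta=\theta\sqrt r=\sqrt R\,(r/R)^2\ge R^{0.46}.$$
Throughout this proof, $T\in[R^2/2,2R^2]$ and $t=T-2r^2$.

If $y\in\mathcal C(R)$, then (4.3) and (4.5) show that $Y(T-r^2)\in\mathcal C(r)$ w.o.p. By the Markov property and boundedness of $G$,
$$G_{r^2}(Y(T-r^2))\prec\eta,\qquad G_T(y)\prec\eta. \tag{6.2}$$

**Step 1.** *Suppose that $y,y'\in\mathcal C(R)$ have the same $\rho$ and $c$, and that $P_t(M_y-M_{y'})(x)\prec\Delta$ for $|x|\le3r\Lambda$. Then*
$$G_T(y)-G_T(y')\prec\theta\eta. \tag{6.3}$$

Let $A\prec\sqrt R$ be a flatness bound for both configurations. Restrict both to the labels $|k-c|\le\rho R\Lambda-2A$. They remain in $\mathcal C(R)$, and now $\max_k|y_k-y_k'|\prec\sqrt R$. The values of $P_tM$ on $[-R,R]$ change negligibly, and so does $G_T$, by Lemma 4.2.

Drive the two systems by the same Brownian motions. By (4.2),
$$N(t,x)-N'(t,x)\prec\Delta+R^{1/4}\prec\Delta,\qquad |x|\le3r\Lambda.$$
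By (4.3) and (4.4), w.o.p. both counting functions have increments comparable to $u$ on all subintervals of $[-R,R]$ of length $u\ge\Lambda^C$. Therefore, with $J=\{k:|Y_k(t)|\le2r\Lambda\}$,
$$|J|\prec r,\qquad \max_{k\in J}|Y_k(t)-Y_k'(t)|\prec\Delta.$$

Let $\hat Y,\hat Y'$ be obtained by restricting both systems to $J$ at time $t$. W.o.p. this does not change the counting functions on $|x|\le r\Lambda$. By Lemma 4.2 at scale $r$, we have $\hat N(T,0)=N(T,0)$ w.o.p. Conditioning on $\mathcal F_{T-r^2}$, we see that
$$U:=G_{r^2}(\hat Y(T-r^2))$$
differs from $G_{r^2}(Y(T-r^2))$ negligibly in $L^1$. So $\mathbf EU-G_T(y)$ is negligible, and $U\prec\eta$ by (6.2). The same holds for the analogous variable $U'$.

We may therefore truncate $G_{r^2}$ at $\pm\Lambda^C\eta$. Lemma 2.2, applied conditionally on $\mathcal F_t$ over a time interval of length $r^2$, gives
$$\mathbf EU-\mathbf EU'\prec\eta\,\Delta\sqrt{r/r^2}=\theta\eta.$$
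This proves (6.3).

**Step 2.** *Lattices: slope and offset.* Let $\lambda(\rho,c)$ be the configuration $y_k=(k-c)/\rho$ with labels $|k-c|\le1/\varepsilon$. Put $\Gamma(T,c)=G_T(\lambda(1,c))$. Brownian scaling gives the exact identity
$$G_T(\lambda(\rho,c))=\Gamma(\rho^2T,c). \tag{6.4}$$
Suppose that $c\prec\varepsilon R^2+\sqrt R$. Write $c=c_0+c_1$ with $c_0\in\ell\mathbb Z$ and $|c_1|\le\ell$. Then $\Gamma(T,c)=e^{\varepsilon c_0}\Gamma(T,c_1)$, and $\varepsilon c_0\prec\theta$. The mass functions of $\lambda(1,c_1)$ and $\lambda(1,0)$ differ by $O(1)$. Hence (6.2) and (6.3) give
$$\Gamma(T,c)=\Gamma(T,0)+O_\prec(\theta\eta). \tag{6.5}$$

**Step 3.** *Lattices: time.* Let $0\le s\prec R^{11/6}$, and start from $\lambda(1,0)$. By (4.1), uniformly in $|x|\le R\Lambda$,
$$M(s,x)-M_{\lambda(1,\varepsilon s/2)}(x)\prec R^{11/24}\le\Delta.$$
So w.o.p. Step 1 applies to $Y(s)$ and $\lambda(1,\varepsilon s/2)$. The Markov property and (6.5) give
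$$\Gamma(T+s,0)=\Gamma(T,\varepsilon s/2)+O_\prec(\theta\eta)=\Gamma(T,0)+O_\prec(\theta\eta). \tag{6.6}$$

**Step 4.** *Conclusion.* Let $y\in\mathcal C(R)$ and $T=R^2$. For every $D$, a shift of labels by a multiple of $\ell$ of size $O(1/\varepsilon)$ multiplies $G_T$ by a factor comparable to $1$. So assume $|c|\le\ell$.

With $h$ from Lemma 4.4 at time $t$, put
$$\rho'=h'(0),\qquad c'=h(0)-\tfrac12\varepsilon\rho'^2t.$$
By (4.3), $\rho'-\rho\prec R^{-1/2}$ and $c'\prec\sqrt R$. Thus $\lambda(\rho',c')$ belongs to $\mathcal C(R)$ with the parameters $\rho,c$ of $y$.

Applying (4.3) to this lattice with $A=1$, we see that its function $h$ equals $h(0)+h'(0)x+O(1)$. By the bound on $h''$, this is within $O_\prec(\Delta)$ of $h(x)$ for $|x|\le3r\Lambda$. So Step 1 applies to $y$ and $\lambda(\rho',c')$. Since $(\rho'^2-1)R^2\prec R^{11/6}$, (6.3)–(6.6) yield
$$G_{R^2}(y)=\gamma+O_\prec(\theta\eta),\qquad \gamma:=\Gamma(R^2,0).$$
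The number $\gamma$ does not depend on $y$. It is $O(1)$, and $\gamma\prec\eta$ by (6.2).

Replace $D$ by $D+\varepsilon\gamma$. This subtracts $\gamma\,\varepsilon\mathbf E_yM(R^2,0)$ from $G_{R^2}(y)$. By Lemma 4.4,
$$\varepsilon\mathbf E_yM(R^2,0)=1+O_\prec(\varepsilon^2R^2+\varepsilon\sqrt R)=1+O_\prec(\theta).$$
Hence the new $G_{R^2}(y)$ is $O_\prec(\theta\eta)$, as required.

### 6.8. Proof of Theorem 4.1

By (2.2), $\mathsf H(\varepsilon^{-1/100},1)$ holds with $D=1$. Apply Proposition 4.5 along the scales $\varepsilon^{-a_i}$, where $a_i=70^{i/300}/100$ and $0\le i\le300$. We obtain $\mathsf H(r,\varepsilon^{1.035})$ for $r=\varepsilon^{-7/10}$.

Take $y$ and $t$ as in the theorem. We have $\varepsilon^{-3/4}(r/R_0)^2=\sqrt r$ and $\varepsilon^{-3/4}/R_0\le r^{-1/6}$. So Lemma 4.4 gives $Y(t-r^2)\in\mathcal C(r)$ w.o.p. The Markov property finishes the proof.

### 6.9. Proof of Proposition 5.1

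By (5.2), $\log M(0,\cdot)$ is $(\varepsilon^{1.17},\varepsilon^{0.54})$-regular. Since $\sqrt{\varepsilon^{0.54}/\tau}=\varepsilon^{1.17}$, part (i) follows from Lemma 7.1.

Condition on $\mathcal F_{t_j}$ and fix $x$. Translate space so that $x=0$, and shift labels so that $|N(t_j,0)|\le\ell$. By (i),
$$|N(t_j,z)-z|\le\varepsilon^{0.16}|z|+C\varepsilon^{-0.46}.$$
Let $\bar y$ be the restriction of $Y(t_j)$ to $|k|\le1/\varepsilon$. It is $(R_0,1,0,\varepsilon^{-3/4})$-flat, and its driving Brownian motions are independent. Both $\mathsf d_{1/R_0,0}(\bar y,Y(t_j))$ and $P_\tau(M_{\bar y}-M(t_j))(0)$ are negligible. By Lemma 4.2, for $t\in[t_{j+1},t_{j+2}]$ we may replace $N(t,0)$ by its value in the system restarted from $\bar y$.

Now (4.1) gives
$$\log M(t_{j+1},0)-\log P_\tau M(t_j)(0)\prec\varepsilon\sqrt{R_0}=\varepsilon^{0.55}.$$
By a union bound, this holds simultaneously at all integer points of a period. It extends to all $x$, since $M$ is monotone and $\log P_\tau M(t_j)$ is $C\varepsilon$-Lipschitz.

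By (i) and Lemma 2.1(ii) with $\kappa=1/R_0$, a given particle moves by $R_0\Lambda$ within time $\tau$ with probability at most $C\varepsilon^{-1}e^{-\Lambda}$. A union bound over one period shows that $\zeta>t_{j+1}$ w.o.p. Repeating this once proves (ii).

For $t\in[t_j,t_{j+2}]$ with $t<\zeta$, part (i) and the bound on displacements give
$$\log M(t,x')=\log M(t_j,x)+O(\varepsilon R_0\Lambda+\varepsilon|x-x'|). \tag{6.7}$$
In our normalization, $f_D(N(t,0))1_{\{t<\zeta\}}$ is therefore bounded, and $M(t_j,0)\asymp\varepsilon^{-1}$. Part (iii) follows from (ii) and Theorem 4.1.

### 6.10. Proof of Proposition 5.2

**Step 1.** *The noise.* On $\{\zeta>t_j\}$, let $V_j$ be the approximating function from Proposition 5.1(i). Put $\tilde N_j=\varepsilon^{-1}(V_j+\log\varepsilon)$. Then
$$\tilde N_j'=1+O(\varepsilon^{0.16}),\qquad |\tilde N_j-N(t_j,\cdot)|\le C\varepsilon^{-0.46}.$$
Define $\beta_0=0$ and $\beta_k-\beta_{k-1}=\mu_k^2\sigma_k^2/\chi$, so that $\beta_k=k+O(1)$. The intervals $J_k=\tilde N_j^{-1}((\beta_{k-1},\beta_k])$ form an $n_*$-periodic partition of the line.

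On $[t_j,t_{j+1})$, define $\xi$ on the circle $\mathbb R/n_*\mathbb Z$ as follows. Its coordinates along the orthonormal functions $|J_k|^{-1/2}1_{J_k}$ are $-dB_k$. On their orthogonal complement, it is an independent auxiliary white noise. If $\zeta\le t_j$, use only the auxiliary noise. By Lévy's characterization, $\xi$ is a white noise.

For $s\in[t_j,t_{j+1})$ with $s<\zeta$, and $y\in J_k$, we have
$$|y-Y_k(s)|\le CR_0\Lambda,\qquad m_k\sigma_k|J_k|^{-1/2}=\varepsilon\sqrt\chi\,M(s,y)\big(1+O(\varepsilon^{0.1}\Lambda)\big). \tag{6.8}$$

**Step 2.** *The mild equation.* Condition on $\mathcal F_{iS}$ and shift time so that $iS=0$. Put
$$b=\varepsilon^{-19/10},\qquad \bar M(t)=Q_tM(0),\qquad \hat M(t)=M(t)1_{\{t<\zeta\}},\qquad \mathcal R(t)=f_D(N(t))1_{\{t<\zeta\}}.$$
Since $\varepsilon\sqrt b=\varepsilon^{0.05}$, (6.7) gives
$$Q_b\hat M(t)=\hat M(t)\big(1+O(\varepsilon^{0.05})\big),\qquad \bar M(t+u,x')=\bar M(t,x)\big(1+O(\varepsilon^{0.05})\big) \tag{6.9}$$
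for $0\le u\le b$ and $|x-x'|\le1$.

Fix $t\le S$ and $x$, and write $u=t+b-s$. Since $M(s,y)e^{-\varepsilon y}$ is periodic, we can test (2.3) against $g_u(x-\cdot)$. On $\{t<\zeta\}$ this gives
$$Q_b\hat M(t)(x)=\bar M(t+b,x)+\mathcal E+\int_0^t\!\!\int\phi\,d\xi, \tag{6.10}$$
where
$$\mathcal E=\frac12\int_0^t\!\!\int g_u''(x-y)\mathcal R(s,y)\,dy\,ds,\qquad \phi(s,y)=1_{\{s<\zeta\}}\sum_km_k\sigma_k|J_k|^{-1/2}g_u(x-Y_k(s))1_{J_k}(y).$$
Let $z=y-x-D\varepsilon u$ and $\omega=e^{|z|/\sqrt u}$. By (6.8) and $u\ge b$, for $y\in J_k$,
$$\Big|\log\frac{g_u(x-Y_k(s))}{g_u(x-y)}\Big|\le C\varepsilon R_0\Lambda+\frac{CR_0\Lambda}{\sqrt b}\Big(1+\frac{|z|}{\sqrt u}\Big).$$
Consequently,
$$\phi(s,y)=\varepsilon\sqrt\chi\,g_u(x-y)\hat M(s,y)\big(1+O(\varepsilon^{0.04}\omega)\big). \tag{6.11}$$

**Step 3.** *The error term.* Fix $n\ge2$, and let $a=\sup_{s\le S,\,y}\|\hat M(s,y)/\bar M(s,y)\|_n$. This is finite by (6.7). By (2.2), $|\mathcal R|\le C\varepsilon\hat M$.

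Let $\mathcal E_j$ be the part of $\mathcal E$ coming from $s\in[t_{j+1},t_{j+2})$, for $j\ge-1$. Let $w_j$ be the integral of $\varepsilon^2+1/u$ over the same range of $s\le t$. Since $u\ge b\ge\tau$,
$$w_j\le C,\qquad \sum_jw_j\le C\varepsilon^{-2},\qquad \sum_jw_j^2\le C\tau.$$
By Lemma 7.2(i), Proposition 5.1(iii) and (6.9),
$$\|\mathcal E_j\|_n\le C\varepsilon aw_j\bar M(t,x),\qquad \|\mathbf E[\mathcal E_j\mid\mathcal F_{t_j}]\|_n\le C\varepsilon^{2.03}aw_j\bar M(t,x),$$
the second bound for $j\ge0$.

The variables $\mathcal E_j-\mathbf E[\mathcal E_j\mid\mathcal F_{t_j}]$ are martingale differences along even $j$, and also along odd $j$. Burkholder's inequality gives
$$\|\mathcal E\|_n\le C_na\big(\varepsilon+\varepsilon\sqrt\tau+\varepsilon^{0.03}\big)\bar M(t,x)\le C_na\,\varepsilon^{0.03}\bar M(t,x). \tag{6.12}$$

**Step 4.** *Comparison.* Put $\varsigma=\varepsilon S^{1/4}\asymp\varepsilon^{1/800}$. By (6.9)–(6.12) and Lemma 7.2(ii), we have $a\le C+C_n(\varepsilon^{0.03}+\varsigma)a$. So $a\le C$ for small $\varepsilon$.

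The solution $\mathcal Z=\mathcal Z^{(i)}$ satisfies
$$Q_b\mathcal Z(t)(x)=\bar M(t+b,x)+\varepsilon\sqrt\chi\int_0^t\!\!\int g_u(x-y)\mathcal Z(s,y)\,d\xi.$$
By (6.9) and Lemma 7.2(iii), $\|Q_b\mathcal Z-\mathcal Z\|_n\le C_n\varepsilon^{0.05}\bar M$. Also $\|\mathcal Z1_{\{\zeta\le t\}}\|_n/\bar M$ is negligible, by Proposition 5.1(ii) and Hölder's inequality.

Subtract the last equation from (6.10), and put $a'=\sup_{s\le S,\,y}\|(\hat M-\mathcal Z)/\bar M\|_n$. We get $a'\le C_n\varsigma a'+C_n\varepsilon^{0.03}$. Hence $a'\le C_n\varepsilon^{0.03}$.

Since $n$ is arbitrary, w.o.p. $\zeta>S$ and
$$|M-\mathcal Z|\le\varepsilon^{0.028}\bar M,\qquad |\mathcal Z-\bar M|\le\varepsilon^{1/900}\bar M$$
on a unit grid in $[0,S]\times[0,n_*]$. By (6.7), (6.9) and Lemma 7.2(iii), these bounds extend to all points, up to constant factors. This proves (5.3).

### 6.11. Proof of Theorem 1.1

**Step 1.** *The periodized system.* By (5.2), $\log M(0,\cdot)$ is $(\frac12S^{-1/2},\varepsilon^{1/1000})$-regular. If the second bound in (5.3) holds in the first $i$ blocks, then Lemma 7.1 shows that $\log M(iS,\cdot)$ is $(S^{-1/2},1)$-regular. By induction, w.o.p. (5.3) holds in all of the first $C\varepsilon^{-1/100}$ blocks, and $\zeta$ does not occur in them.

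Equation (1.4) is linear and preserves order [Mu, Sh]. So the bound
$$\|\log\mathcal Z^{(i+1)}-\log\mathcal Z^{(i)}\|_\infty\le\varepsilon^{1/40},$$
valid at time $(i+1)S$, persists at all later times. Summing over the blocks gives
$$\|\log M(t)-\log\mathcal Z^{(0)}(t)\|_\infty\le C\varepsilon^{0.015},\qquad t\le C\varepsilon^{-4-1/200}.$$
By (2.2), the theorem holds for the periodized system and noise, with error $C\varepsilon^{-1+0.015}$.

**Step 2.** *Removing the periodization.* Mark the periodized objects by tildes. The original and periodized initial mass functions agree on $|x|\le n_*/4$, and both are at most $C\varepsilon^{-1}e^{2\varepsilon|x|}$.

Compare both systems with their common subsystem $|k|\le n_*/3$, using Lemma 2.1(i) with $\kappa=3\varepsilon$. W.o.p.,
$$\mathsf d_{3\varepsilon,0}(Y(t),\tilde Y(t))\le\exp(-\varepsilon^{-8}),\qquad t\le\varepsilon^{-5}.$$
In the region of the theorem, $|\tilde N|\le C\varepsilon^{-5}$ by the bound on displacements. So the relevant masses, and the weight in $\mathsf d_{3\varepsilon,0}$, are at least $\exp(-C\varepsilon^{-4})$. Monotonicity then forces
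$$\tilde N(t,x-1)\le N(t,x)\le\tilde N(t,x+1).$$
By (6.7), $|N-\tilde N|\le CR_0\Lambda$.

Let $\xi$ equal $\tilde\xi$ on $|x|\le n_*/2$, and let it be an independent white noise elsewhere. Let $\mathcal Z,\tilde{\mathcal Z}$ solve (1.4) with these noises, starting from $e^{\varepsilon N(0)}$ and $e^{\varepsilon\tilde N(0)}$. The Burkholder and Gronwall inequalities bound both solutions in $L^n$ by $C_n\exp(C_n\varepsilon^2t+2\varepsilon|x|)$.

Their data and noises differ only where $|x|\ge n_*/4$, and there $e^{2\varepsilon|x|}\le e^{4\varepsilon|x|-\varepsilon n_*/2}$. The same inequalities, now with the weight $e^{4\varepsilon|x|}$, give
$$\|\mathcal Z(t,x)-\tilde{\mathcal Z}(t,x)\|_n\le C_n\exp\big(C_n\varepsilon^2t+4\varepsilon|x|-\varepsilon n_*/2\big).$$
The usual Hölder estimates for the stochastic integrals carry the same factor. By Kolmogorov's criterion, w.o.p. $|\mathcal Z-\tilde{\mathcal Z}|\le\exp(-\varepsilon^{-8})$ throughout the region of the theorem. There $\tilde{\mathcal Z}\ge\frac12e^{\varepsilon\tilde N}\ge\exp(-C\varepsilon^{-4})$ by Step 1. So $H-\tilde H$ is negligible, which completes the proof.

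### 6.12. Proof of Corollary 1.2

Let $\mathsf Z$ solve $\partial_T\mathsf Z=\frac12\partial_X^2\mathsf Z+\mathsf Z\xi$ with $\mathsf Z(0,\cdot)=1$. We use two known results, both as $T\to\infty$.

- The variable $2T^{-1/3}(\log\mathsf Z(T,0)+T/24)$ converges in law to the GOE Tracy–Widom distribution [QS, V].
- The process $\log\mathsf Z(T,\cdot)-\log\mathsf Z(T,0)$ converges in law, locally uniformly, to a standard two-sided Brownian motion [JRS].

Replacing $H(0,x)=\lfloor x\rfloor$ by $x$ changes $H$ by at most $1$. After this replacement, scaling, shear invariance and stationarity in space show that $\varepsilon H(t,x)$ has the same law, as a process in $x$, as
$$\varepsilon x+\tfrac12D\varepsilon^2t+\log\mathsf Z\big(T,\ \varepsilon^2\chi(x-x_0)/D\big),\qquad x_0:=-\tfrac12D\varepsilon t+\frac T{24\varepsilon}.$$
Put $\mathfrak h(a)=\log\mathsf Z(T,\chi a/D)+T/24$. By Theorem 1.1, locally uniformly in $a$, in probability,
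$$N(t,x_0+\varepsilon^{-2}a)=\varepsilon^{-2}a+\varepsilon^{-1}(\mathfrak h(a)+o(1)).$$
The processes $\mathfrak h-\mathfrak h(0)$ are tight, and $\varepsilon\mathfrak h(0)\to0$. So we can invert:
$$Y_{\lfloor a/\varepsilon^2\rfloor}(t)=x_0+\varepsilon^{-2}a-\varepsilon^{-1}(\mathfrak h(a)+o(1)).$$
Both assertions follow, since $D/\nu\to1$.

## 7. Appendix: Technical Lemmata

The first lemma iterates a logarithmic gradient bound of Hamilton's type [Ham].

**Lemma 7.1.** *Let $U_0$ be $(\alpha,\delta)$-regular, and suppose that $\|U_{j+1}-\log P_\tau e^{U_j}\|_\infty\le\delta$ for $0\le j<n$, where $\tau>0$ is arbitrary. Then $U_n$ is $(\alpha+C\sqrt{\delta/\tau}\log(2n),\ \delta)$-regular.*

*Proof.* The semigroup $\mathcal T_tU=\log P_te^U$ contracts the supremum norm and preserves the bound $|V'-\varepsilon|\le\alpha$. Also $(\mathcal T_tU)''\ge-1/t$, by convexity of logarithmic Laplace transforms.

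If $U$ is $(\alpha',\delta')$-regular, these facts give, for every real $u$,
$$u\big((\mathcal T_tU)'(x)-\varepsilon\big)\le\alpha'|u|+2\delta'+u^2/2t.$$
Taking $u=\pm2\sqrt{\delta't}$, we get $|(\mathcal T_tU)'-\varepsilon|\le\alpha'+2\sqrt{\delta'/t}$.

Let $2^m\le n<2^{m+1}$. By contraction, $U_{n-2^m}$ is $(\alpha,2^m\delta)$-regular. Next, $U_{n-2^i}$ is within $2^i\delta$ of $\mathcal T_{2^i\tau}U_{n-2^{i+1}}$. So if $U_{n-2^{i+1}}$ is $(\alpha',2^{i+1}\delta)$-regular, then $U_{n-2^i}$ is $(\alpha'+2\sqrt{2\delta/\tau},\,2^i\delta)$-regular. Iterate down to $U_{n-1}$, and take one more step. ∎

**Lemma 7.2.** *Let $\mathcal Z$ solve (1.4) with $n_*$-periodic noise and deterministic initial data whose logarithm is $(S^{-1/2},1)$-regular. Put $\bar M(t)=Q_t\mathcal Z(0)$ and $\mathcal I=\mathcal Z-\bar M$. Let $b,\varsigma,z,\omega$ be as in Section 6.10, and let $n\ge2$.*

*(i) For $s+u\le2S$,*
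$$\int|g_u''(x-y)|\bar M(s,y)\,dy\le C(\varepsilon^2+1/u)\bar M(s+u,x).$$

*(ii) Let $t\le t'\le2S$ and $u=t'-s$. If $\phi$ is predictable and $\|\phi(s,y)\|_n\le a\varepsilon\omega g_u(x-y)\bar M(s,y)$, then*
$$\Big\|\int_0^t\!\!\int\phi\,d\xi\Big\|_n\le C_na\varsigma\bar M(t',x).$$

*(iii) For $t\le S$, we have $\|\mathcal I\|_n\le C_n\varsigma\bar M$ and $\|Q_b\mathcal I-\mathcal I\|_n\le C_n\varepsilon^{0.1}\bar M$. The oscillation of $\mathcal I$ on a unit square has $L^n$ norm at most $C_n\varepsilon\bar M$.*

*Proof.* Let $V$ be the approximating function, and put $\Theta(s,y)=\exp(V(y+D\varepsilon s)-D\varepsilon^2s/2)$. Completing the square shows that
$$\frac{g_u(x-y)\Theta(s,y)}{g_u(z)\Theta(s+u,x)}\in\big[e^{-|z|/\sqrt S},\ e^{|z|/\sqrt S}\big].$$
Integrating at $s=0$ gives $\bar M\asymp\Theta$ up to time $2S$. Thus
$$g_u(x-y)\bar M(s,y)\le C\omega^2g_u(z)\bar M(s+u,x).$$
Together with $|g_u''(x-y)|\le C(\varepsilon^2+1/u)\,\omega\,g_u(x-y)$, this proves (i).

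The $n_*$-periodization of $\omega^3g_u(z)$ has integral $O(1)$ over a period and supremum $O(u^{-1/2})$. By the Burkholder and Minkowski inequalities, the square of the norm in (ii) is at most
$$C_na^2\varepsilon^2\bar M(t',x)^2\int_0^{2S}u^{-1/2}\,du.$$
This proves (ii). Applying (ii) to the Picard iterates of (1.4) gives $\|\mathcal Z\|_n\le2\bar M$ for small $\varepsilon$, and then the first bound in (iii).

For $Q_b\mathcal I-\mathcal I$, the kernel is $g_{u+b}-g_u$, with $u=t-s$. For $u\le b$, estimate its two terms separately. For $u>b$, write it as $\frac D2\int_u^{u+b}g_v''\,dv$. The squared norm is then at most
$$C_n\varepsilon^2\bar M^2\Big(\sqrt b+\int_b^Sb^2(\varepsilon^4+u^{-2})u^{-1/2}\,du\Big)\le C_n\varepsilon^{0.2}\bar M^2.$$
The same splitting gives, within a unit square,
$$\|\mathcal I(t,x)-\mathcal I(t',x')\|_n\le C_n\varepsilon\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)\bar M(t,x).$$
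Kolmogorov's criterion gives the last assertion. ∎

## References

[AD] S. Armstrong, P. Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. *Electron. J. Probab.* 29 (2024).

[ATW] M. Arnaudon, A. Thalmaier, F.-Y. Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. *Bull. Sci. Math.* 130 (2006).

[BBR] S. Banerjee, A. Budhiraja, P. Rudzis. Bi-infinite systems of singularly interacting Brownian particles and the KPZ equation. arXiv:2607.05671.

[BG] L. Bertini, G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. *Comm. Math. Phys.* 183 (1997).

[DGP] J. Diehl, M. Gubinelli, N. Perkowski. The Kardar–Parisi–Zhang equation as scaling limit of weakly asymmetric interacting Brownian motions. *Comm. Math. Phys.* 354 (2017).

[DT] A. Dembo, L.-C. Tsai. Equilibrium fluctuation of the Atlas model. *Ann. Probab.* 45 (2017).

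[GJ] P. Gonçalves, M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. *Arch. Ration. Mech. Anal.* 212 (2014).

[GRS] P. Gonçalves, M. C. Ricciuti, G. Schütz. Stochastic Burgers equation from non-product stationary measures via a generalised second-order Boltzmann–Gibbs principle. arXiv:2510.13549.

[Ham] R. S. Hamilton. A matrix Harnack estimate for the heat equation. *Comm. Anal. Geom.* 1 (1993).

[Har] T. E. Harris. Diffusion with "collisions" between particles. *J. Appl. Probab.* 2 (1965).

[HQ] M. Hairer, J. Quastel. A class of growth models rescaling to KPZ. *Forum Math. Pi* 6 (2018).

[HR] J. M. Harrison, M. I. Reiman. Reflected Brownian motion on an orthant. *Ann. Probab.* 9 (1981).

[JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen. Ergodicity and synchronization of the Kardar–Parisi–Zhang equation. arXiv:2211.06779.

[KPS] I. Karatzas, S. Pal, M. Shkolnikov. Systems of Brownian particles with asymmetric collisions. *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016).

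[Mu] C. Mueller. On the support of solutions to the heat equation with noise. *Stochastics Stochastics Rep.* 37 (1991).

[NQR] M. Nica, J. Quastel, D. Remenik. One-sided reflected Brownian motions and the KPZ fixed point. *Forum Math. Sigma* 8 (2020).

[PP] S. Pal, J. Pitman. One-dimensional Brownian particle systems with rank-dependent drifts. *Ann. Appl. Probab.* 18 (2008).

[QS] J. Quastel, S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. *J. Amer. Math. Soc.* 36 (2023).

[S] A. Sarantsev. Infinite systems of competing Brownian particles. *Ann. Inst. H. Poincaré Probab. Statist.* 53 (2017); arXiv:1403.4229.

[Sh] T. Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. *Canad. J. Math.* 46 (1994).

[SS] T. Sasamoto, H. Spohn. Point-interacting Brownian motions in the KPZ universality class. *Electron. J. Probab.* 20 (2015).

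[V] B. Virág. The heat and the landscape I. arXiv:2008.07241.

[WFS] T. Weiss, P. Ferrari, H. Spohn. *Reflected Brownian Motions in the KPZ Universality Class.* Springer, 2017.

[Y] K. Yang. KPZ equation from ASEP plus general speed-change drift. arXiv:2409.10513.
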